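\documentclass[11pt,oneside]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CI}{\mathcal{I}}
\newcommand{\CK}{\mathcal{K}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CZ}{\mathcal{Z}}
\newcommand{\fy}{\mathfrak{y}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\rmm}{\mathrm{m}}
\newcommand{\rmb}{\mathrm{b}}
\newcommand{\rme}{\mathrm{e}}
\newcommand{\md}{\mathrm{mid}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\U}{\mathrm{U}}
\newcommand{\Hint}{\CH^{\mathrm{int}}_\kappa}
\newcommand{\qbin}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\DeclareMathOperator{\Hom}{Hom}
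\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Herm}{Herm}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\newtheorem{conjecture}[subsubsection]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remark}[subsubsection]{Remark}
\numberwithin{equation}{subsection}

\title[Integral Hecke operators at inert primes]{Integral Hecke operators for unitary Shimura varieties at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Fakhruddin and Pilloni on the action of the integral Hecke algebra on coherent cohomology for the Shimura varieties of $\GU(a,b)$ over an imaginary quadratic field, at an odd inert prime. There is no condition on the signature or on the weight. In irregular weights the proof rests on a cancellation between different double cosets, which we deduce from a $p$-adic estimate for exponential sums on Heisenberg groups.
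\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $p$ be a prime at which a Shimura variety has hyperspecial level. The coherent cohomology of its automorphic vector bundles has a natural $p$-integral structure, but the spherical Hecke algebra at $p$ acts, a priori, only after $p$ is inverted. For modular forms of weight $k$, the sum over the subgroups of order $p$ acts integrally after division by $p^{\min(1,k)}$. Fakhruddin and Pilloni \cite{FP} conjectured a general form of this fact, modelled on the Katz--Mazur inequality and on estimates of V.~Lafforgue \cite{Laf}.

Let $\bar S$ be a smooth projective toroidal compactification of the integral model, with boundary $D$. Let $\CV_\kappa$ be the canonical extension of the automorphic bundle of weight $\kappa$, and let $\chi$ be the dominant representative of its infinitesimal character. The Hecke algebra has the Satake basis $[V_\lambda]$, indexed by the Galois invariant dominant coweights $\lambda$. The \emph{integral Hecke algebra} $\Hint$ is the ring generated by the elements
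\[
p^{\langle\lambda,\chi\rangle}[V_\lambda].
\]

\begin{conjecture}[{\cite[Conj.~4.16]{FP}}]\label{conj}
The algebra $\Hint$ acts on $R\Gamma(\bar S,\CV_\kappa)$ and on $R\Gamma(\bar S,\CV_\kappa(-D))$, extending the usual action after inverting $p$.
\end{conjecture}

The conjecture is proved in \cite{FP} for Hilbert modular varieties, after earlier work of Emerton, Reduzzi and Xiao \cite{ERX}. For unitary groups at split places, \cite{FP} constructs the operators attached to a set of generators and leaves open whether they commute. For symplectic groups it constructs the operator attached to the minuscule coweight. Further operators for $\mathrm{GSp}_4$ appear in work of Pilloni \cite{Pil}, and a result for Siegel varieties has been announced by Rapoport \cite{Rap}. The bounds on Hecke eigenvalues that the conjecture implies are studied by Boxer and Pilloni \cite{BP}.

The method of \cite{FP} uses local models and therefore requires minuscule coweights. At an inert prime, a unitary similitude group has at most one non-central minuscule coweight up to the center. The aim of this paper is to treat such primes.

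\begin{theorem}\label{main}
Let $E$ be an imaginary quadratic field and let $p$ be an odd prime which is inert in $E$. Then Conjecture \ref{conj} holds for the Shimura varieties of $\GU(a,b)$ over $E$ with hyperspecial level at $p$, for every signature $(a,b)$ and every weight $\kappa$.
\end{theorem}

The action is given by canonical cohomological correspondences, and it is an action in the derived category. In particular, $\Hint$ acts on the cohomology modulo every power of $p$, and it preserves the integral lattices in the rational cohomology, which is \cite[Conj.~4.15]{FP}.

The main difficulty occurs when $\chi$ is singular. The individual double cosets in a generator of $\Hint$ are then in general not integral. For example, take signature $(a,a)$ and the bundle of hermitian modular forms of scalar weight $a$. Let $T_1$ be the double coset of $(1,0,\dots,0,-1)$. The theorem asserts that
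\[
p^{-a}\Bigl(T_1+\frac1{1+p}\Bigr)
\]
acts integrally, in all cohomological degrees. Thus two different correspondences have to cancel modulo $p^a$.

Our proof has three steps. First, integrality can be tested at the generic points of the special fiber of the Hecke correspondence. At these points we show that the biconnected part of the isogeny has a smooth deformation space. The branches through such a point are then indexed by a Heisenberg group, which comes from the \'etale and multiplicative parts. Second, we estimate the sum over the branches. We decompose the Hecke function on the Heisenberg group into pieces, each of which is summed by Fourier analysis on the center and by a trace along a finite flat group scheme in the other directions. The constants in this decomposition are exponential sums over hermitian matrices, for which we prove a bound of Ax--Katz type. Third, a depth argument on the minimal compactification extends the correspondences to the boundary, and shows that they satisfy all the relations which hold in characteristic zero.

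Let us compare this with related constructions. Sums over matrices of given rank occur in Andrianov's theory of Hecke operators on Fourier expansions \cite{An}. The Heisenberg structure is a case of generalized Serre--Tate theory, as in Moonen \cite{Mo}; we construct what we need directly. Correspondences with supports in coherent cohomology are used by Chatzistamatiou and R\"ulling \cite{CR}. In signature $(1,n-1)$, Li, Rapoport and Zhang \cite{LRZ} define integral Hecke operators at inert primes on K-groups, where no normalization by powers of $p$ is involved. Our generators are the ones in the formula for the Satake transform of Liu, Tian, Xiao, Zhang and Zhu \cite{LTXZZ}.

We do not prove Conjecture \ref{conj} for unitary groups over general CM fields. Both Proposition \ref{generic} and the Fourier analysis in \S\ref{ss:estimate} use that the base field of the unitary group at $p$ is $\BQ_p$.

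The paper is organized as follows. In \S3 we give generators of $\Hint$ and state the integrality theorem for them. In \S4 we study the generic points of the Hecke correspondences, and in \S5 the exponential sums. In \S6 we prove the integrality theorem, and in \S7 we deduce Theorem \ref{main}.

\section{Notations}

We keep $E$ and $p$ as in Theorem \ref{main}. Let $O_p=O_E\otimes\BZ_p$, with fraction field $E_p$ and residue field $\BF$. Let $W=W(\bar\BF)$, and let $\tau,\bar\tau$ be the two embeddings of $O_p$ in $W$. Let $C$ be a completed algebraic closure of $W[1/p]$, with $\val(p)=1$. Lengths of $O_C$-modules are normalized so that $O_C/p$ has length one. We write $x_+=\max(x,0)$.

Let $X$ be a $p$-divisible group over $O_C$. For a lattice $\Lambda\subset V_pX$, we denote by $X_\Lambda$ the $p$-divisible group isogenous to $X$ with Tate module $\Lambda$, and similarly for abelian schemes. We write $\Lie\Lambda$ for the lattice $\Lie X_\Lambda$ in $\Lie X[1/p]$. For $\Lambda\subset\Lambda'$, we let $\deg(\Lambda'/\Lambda)$ be the length of $\Lie\Lambda'/\Lie\Lambda$. This is the degree of the kernel of $X_\Lambda\to X_{\Lambda'}$ in the sense of \cite{Far}.

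We set $q=-p$ and denote by $\qbin{m}{k}$ the Gaussian binomial coefficient with base $q$. It is zero unless $0\le k\le m$.

\section{The integral Hecke algebra}

\subsection{The Shimura variety}
Fix a hermitian space over $E$ of signature $(a,b)$, with $a,b\ge1$, which has a self-dual lattice at $p$. Put $n=a+b$ and $d=ab$. Let $S$ be the smooth integral model over $O_p$ of the associated Shimura variety, with neat level away from $p$. It has relative dimension $d$, and it parametrizes abelian schemes $A$ with $O_E$-action, prime-to-$p$ polarization and level structure. The $\tau$-part $H$ of the de Rham homology of $A$ has the Hodge filtration
\[
0\to\CL_2\to H\to\CL_1\to0 .
\]
Here $\CL_1=(\Lie A)_\tau$ has rank $a$, and the polarization identifies $\CL_2$ with the dual of $(\Lie A)_{\bar\tau}$.

Let $\kappa=(\alpha_1\ge\dots\ge\alpha_a;\beta_1\ge\dots\ge\beta_b)$ be a weight. Let $V_\kappa$ be any representation of $\GL_a\times\GL_b$ on a free $O_p$-module whose generic fiber is irreducible of highest weight $\kappa$. Applying it to $(\CL_1,\CL_2)$ gives the bundle $\CV=\CV_\kappa$. We omit twists by the similitude character, since they rescale the Hecke operators and their normalization by inverse factors. Put $\rho=(\frac{n-1}2,\dots,\frac{1-n}2)$, and let
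\[
\chi=(\chi_1\ge\dots\ge\chi_n)
\]
be the decreasing rearrangement of $\kappa+\rho$.

\subsection{Generators}
We view an element $T$ of the Hecke algebra as a function of two lattices which are self-dual up to a scalar. In characteristic zero it acts on sections of $\CV$ by
\[
(TF)(A)=\sum_{\Lambda'}T(\Lambda,\Lambda')\,\varphi^{-1}F(A_{\Lambda'}),\qquad \Lambda=T_pA,
\]
where $\varphi\colon A\to A_{\Lambda'}$ is the natural quasi-isogeny. A dominant Galois invariant coweight is a sequence $\lambda_1\ge\dots\ge\lambda_n$ of integers with $\lambda_i+\lambda_{n+1-i}$ constant. Its double coset consists of the pairs for which $\Lambda'$ has elementary divisors $p^{-\lambda_i}$ relative to $\Lambda$. With these signs, $\Hint$ is generated by the $p^{\langle\lambda,\chi\rangle}[V_\lambda]$.

Two self-dual lattices have \emph{type} $s$ if their coweight is $(1^s,0^{n-2s},(-1)^s)$. Let $T_s$ be the characteristic function of this double coset. Let $\langle p\rangle$ correspond to $(1^n)$ and, for $n=2m$, let $\Pi$ correspond to $(1^m,0^m)$. For $0\le t\le n$ set
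\begin{equation}\label{theta}
\Theta_t=\sum_{0\le s\le n/2}\qbin{n-2s}{t-s}T_s .
\end{equation}
By \cite[App.~B]{LTXZZ}, in the form given in \cite[\S3.5]{LRZ}, we have
\begin{equation}\label{satake}
\Sat(\Theta_t)=p^{t(n-t)}\,e_t .
\end{equation}
Here $e_t$ is the $t$-th elementary symmetric function in the $n$ Satake parameters of the base change to $\GL_n(E_p)$. The formula is stated there for $t\le n/2$, and both sides are invariant under $t\mapsto n-t$. Put
\[
c_t=\sum_{i=1}^t(\chi_i-\chi_{n+1-i}).
\]

\begin{lemma}\label{generators}
The ring $\Hint$ is generated by $(p^{\chi_1+\dots+\chi_n}\langle p\rangle)^{\pm1}$, by the elements
\[
p^{c_t-t(n-t)}\,\Theta_t\qquad(1\le t\le n/2),
\]
and, if $n=2m$, by $p^{\chi_1+\dots+\chi_m-m^2/2}\,\Pi$.
\end{lemma}
\begin{proof}
Let $m_\lambda$ be the sum over the orbit of $\lambda$ under the relative Weyl group. Then $[V_\lambda]-m_\lambda$ is an integral combination of the $m_\mu$ with $\mu<\lambda$, and $\langle\lambda-\mu,\chi\rangle$ is a non-negative integer for such $\mu$. Hence the $p^{\langle\lambda,\chi\rangle}m_\lambda$ form a basis of $\Hint$. By induction on $\lambda$, the ring is generated by any family $p^{\langle\lambda,\chi\rangle}f_\lambda$, where $\lambda$ runs through generators of the monoid of coweights and $f_\lambda$ is an integral invariant with leading term $m_\lambda$. By \eqref{satake}, the listed elements form such a family.
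\end{proof}

The first generator is induced by an automorphism of $(S,\CV)$, because the isogeny $p$ acts on $\CV$ by $p^{\chi_1+\dots+\chi_n}$.

\subsection{The integrality theorem}\label{ss:corr}
For $\gamma\in\{0,1\}$, let $\CI_\gamma$ be the moduli space of triples $(A,A',\varphi)$ as follows. Here $A$ and $A'$ are points of $S$, and $\varphi\colon A\to A'$ is an $O_E$-linear quasi-isogeny which respects the level structures and multiplies the polarization by $p^\gamma$. We require that
\begin{equation}\label{ff}
f=p^{1-\gamma}\varphi\quad\text{and}\quad f'=p\varphi^{-1}
\end{equation}
are isogenies. Then $\CI_\gamma\to S\times S$ is finite and unramified. The projections $p_1,p_2$ are proper, and they are finite \'etale after inverting $p$.

By Hamacher \cite[Thm.~1.1, Thm.~1.2]{Ham}, for every Newton stratum $S^{\mathbf b}$ in the special fiber, the reduced Rapoport--Zink space $M^{\mathbf b}$ satisfies
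\begin{equation}\label{hamacher}
\dim S^{\mathbf b}+\dim M^{\mathbf b}\le d .
\end{equation}
Hence the special fiber of $\CI_\gamma$ has dimension at most $d$.

Let $\CZ=\CZ_\gamma$ be the closure of the generic fiber in $\CI_\gamma$, and let $\omega_{\CZ/S}=H^0(p_1^!\CO_S)$. This is the lowest cohomology sheaf of a dualizing complex, so it satisfies Serre's condition $S_2$. On the generic fiber it is trivialized by the trace. A Hecke function $T$ supported on $\CZ[1/p]$ therefore defines a section
\[
\sigma_T=T\cdot\varphi^{-1}\otimes\tr\ \in\ \Gamma\bigl(\CZ[1/p],\ \mathcal{H}om(p_2^*\CV,p_1^*\CV)\otimes\omega_{\CZ/S}\bigr).
\]
We call $T$ \emph{integral} if $\sigma_T$ extends over $\CZ$. It then defines a map $p_2^*\CV\to p_1^!\CV$.

\begin{theorem}\label{local}
The elements $p^{c_t-t(n-t)}\Theta_t$ and $p^{\chi_1+\dots+\chi_m-m^2/2}\Pi$ of Lemma \ref{generators} are integral.
\end{theorem}

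To prove this we may extend scalars to $W$, and we do so until the end of \S6. By the $S_2$ property, it suffices to check the assertion at one closed point of each irreducible component of the special fiber of $\CZ$.

\section{Generic points of the Hecke correspondences}

\subsection{Split triples}
By a \emph{triple} we mean $(X,X',\varphi)$, where $X$ and $X'$ are principally polarized $p$-divisible groups with $O_p$-action of the same signature, and $\varphi$ is a quasi-isogeny as in \S\ref{ss:corr}. We allow any rank and signature, and we use the notations $H,\CL_1,\CL_2,f,f'$ as before. Over an algebraically closed field of characteristic $p$, a triple with $\gamma=0$ is the product of its ordinary part and its biconnected part.

\begin{definition}
A triple over an algebraically closed field of characteristic $p$ is \emph{split} if the rank of $f$ on $H$ is the sum of its ranks on $\CL_1$ and $\CL_2$, and the same holds for $f'$.
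\end{definition}

Since $ff'$ and $f'f$ vanish modulo $p$, for a split triple there are bases of the $\CL_i$ and $\CL_i'$ in which $f$ and $f'$ are the reductions of $\diag(p^{1-\gamma+\nu_i})$ and $\diag(p^{1-\nu_i})$. Here $\nu_i$ is a tuple with entries in $\{-1,0,1\}$ if $\gamma=0$, and in $\{0,1\}$ if $\gamma=1$. We call $\nu=(\nu_1;\nu_2)$ the \emph{invariant} of the triple. If $\gamma=0$, then $\nu$ has $s$ entries $1$ and $s$ entries $-1$, where $s$ is the rank of $f$ on $H$. If $\gamma=1$, half of its entries are $1$. We call a split triple \emph{pure} if $\gamma=1$, or if one of $\nu_1,\nu_2$ has no zero entry. Finally we put
\[
\delta(\nu)=\sum_{x\in\nu_1,\ y\in\nu_2}(y-x)_+ .
\]

\begin{proposition}\label{generic}
Let $z$ be a geometric generic point of the special fiber of $\CZ_\gamma$. If $\gamma=1$, the triple at $z$ is split. If $\gamma=0$, its biconnected part is split and pure.
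\end{proposition}
\begin{proof}
The closure of $z$ has dimension $d$, so $z$ is a generic point of the special fiber of $\CI_\gamma$. Let $K$ be its field of definition. By Serre--Tate theory, a deformation of the triple over $K[[x]]$ gives a point of $\CI_\gamma$, whose generic point again maps to $z$. Hence the $p$-rank and the ranks of $f$ and $f'$ on the $\CL_i$ are constant in every such deformation. We construct deformations which contradict this. For $\gamma=0$ we replace the triple by its biconnected part, and keep the ordinary part constant.

Let $\mathfrak S=W(K)[[x]]$, with $\sigma(x)=x^p$. By \cite[\S1]{Lau}, $p$-divisible groups over $K[[x]]$ are equivalent to free $\mathfrak S$-modules $M$ with a linear map $\phi\colon M\to\sigma^*M$ whose cokernel is killed by $p$. The equivalence respects duality, and the cokernel is the Lie algebra. In the unitary case the polarization determines the $\bar\tau$-part from the $\tau$-part. The datum is thus a free module $P$ with a map $\iota\colon P\to\sigma^*P^\vee$ whose cokernel is killed by $p$. The other half of $\phi$ is $p(\iota^\vee)^{-1}$, up to a constant unit.

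Over $K$, use $\varphi$ to identify the two isocrystals. We obtain lattices $P,P'$ and one map $\iota$. Put $\tilde H=\sigma^*P^\vee$ and $L=\iota P$, and define $\tilde H',L'$ in the same way. Any two simplices of a building lie in an apartment, so there is a basis $v_j$ with
\[
\tilde H=\langle v_j\rangle,\quad L=\langle p^{\mu_j}v_j\rangle,\quad
\tilde H'=\langle p^{-\lambda_j}v_j\rangle,\quad L'=\langle p^{\mu'_j-\lambda_j}v_j\rangle ,
\]
where $\mu_j,\mu'_j\in\{0,1\}$ and $\gamma-1\le\lambda_j\le1$. The pair $(L,L')$ is isomorphic to $(P,P')$. So the tuple $\lambda+\mu-\mu'$ is a permutation of $(\gamma-\lambda_j)_j$. It has the same sum as $\lambda$, and it is therefore a permutation of $\lambda$.

Suppose that $\mu\ne\mu'$. Then some entry of $\lambda$ is raised by one, and some entry of the next value is lowered by one. That is, there are $j,k$ with
\[
(\mu_j,\mu'_j)=(1,0),\qquad(\mu_k,\mu'_k)=(0,1),\qquad\lambda_k=\lambda_j+1 .
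\]
Let $g$ send $v_k$ to $v_k+xv_j$ and fix the other basis vectors. It stabilizes $\tilde H\otimes\mathfrak S$ and $L'\otimes\mathfrak S$, so $g\iota$ defines a deformation of the triple. On the plane $\langle v_j,v_k\rangle$, both $f$ and $f'$ induce zero on the graded pieces at $x=0$. At the generic point, if $\lambda_j=\gamma-1$, then $f(v_k+xv_j)=xp^{-\lambda_j}v_j$ is nonzero in $\CL_2'$. Otherwise $\lambda_k=1$, and $f'(p^{-1}v_k)=v_k=-xv_j$ is nonzero in $\CL_1$. In both cases a rank has increased. Hence $\mu=\mu'$, and the triple is split.

Now let $\gamma=0$, and suppose that the triple is not pure. Then there are $j,k$ with $\lambda_j=\lambda_k=0$, $\mu_j=1$ and $\mu_k=0$. Choose a permutation $w$ with $\lambda_{w(i)}=-\lambda_i$ for all $i$ which exchanges $j$ and $k$. Let $v_i^*$ be the basis of $P$ dual to the $v_i$, and put $\iota_1(v_i^*)=p^{\mu_{w(i)}}v_{w(i)}$. Then $\iota_1P=L$ and $\iota_1P'=L'$. Hence $(1-x)\iota+x\iota_1$ defines a deformation of the triple. The entries of $\phi$ modulo $p$ are rational functions of $x$ which are regular at $x=1$. At $x=1$, the map $\phi$ exchanges $v_j^*$ and $v_k$ up to units. So $\phi$ is not nilpotent modulo $p$ over $K(x)$. The generic fiber of the deformation is therefore not biconnected, and the $p$-rank has increased.
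\end{proof}

All the ranks involved are generically constant. So the conclusion of Proposition \ref{generic} also holds at a dense set of closed points of the special fiber of $\CZ_\gamma$.

\subsection{Deformations of pure triples}

\begin{lemma}\label{smooth}
Let $R$ be the universal deformation ring of a split pure triple over $\bar\BF$ with invariant $\nu$. Assume that $R[1/p]\ne0$. Then $R$ is formally smooth over $W$, and the following hold at each $O_C$-point of $R$.
\begin{enumerate}
\item[(i)] The elementary divisors of $\varphi$ on $\CL_i$ are $p^{\nu_i}$.
\item[(ii)] If $\gamma=0$, the two Tate modules $\Lambda,\Lambda'$ have type $s$, where $s$ is the number of entries $1$ in $\nu$. Moreover
\[
\Lie(\Lambda+\Lambda')=\Lie\Lambda+\Lie\Lambda',\qquad \Lie(\Lambda\cap\Lambda')=\Lie\Lambda\cap\Lie\Lambda'.
\]
\item[(iii)] The Jacobian of the projection to the deformation space of $X$ has valuation at least $\delta(\nu)$.
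\end{enumerate}
\end{lemma}
\begin{proof}
Let $d_0$ be the relative dimension of the deformation space of $X$. By Grothendieck--Messing theory, a tangent vector of $R/p$ is a pair of elements of $\Hom(\CL_2,\CL_1)$ and $\Hom(\CL_2',\CL_1')$ which is compatible with $f$ and $f'$. For the two matrix entries $\vartheta,\vartheta'$ belonging to $x\in\nu_1$ and $y\in\nu_2$, this means
\[
p^{1-\gamma+x}\vartheta=p^{1-\gamma+y}\vartheta',\qquad p^{1-x}\vartheta'=p^{1-y}\vartheta\qquad\text{in }\bar\BF .
\]
By purity, one of these two relations is nontrivial. So the tangent space has dimension at most $d_0$. On the other hand $\dim R[1/p]=d_0$, because isogenies deform uniquely in characteristic zero. Hence $R$ is formally smooth.

For $\gamma=1$, assertion (i) follows by counting the unit elementary divisors of $f$ and $f'$. Let $\gamma=0$. The type of $(\Lambda,\Lambda')$ is constant on $\Spec R[1/p]$, so we may compute it at a $W$-point. Over $W$ the kernel of $f\colon X[p]\to X'[p]$ is flat, since $p>2$, by \cite[Cor.~3.3.6]{Ray}. Hence $f$ has the same rank on the Tate module and on the Dieudonn\'e module modulo $p$, and the type is $s$.

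The isogenies $X_\Lambda\to X_{\Lambda+\Lambda'}$ and $X_{\Lambda\cap\Lambda'}\to X_\Lambda$ are dual to each other and have height $2s$. So $\deg((\Lambda+\Lambda')/(\Lambda\cap\Lambda'))=2s$. On the other hand, the ranks of $f$ and $f'$ show that $\varphi$ has $2s$ elementary divisors $p^{\pm1}$ on $\Lie=\CL_1\oplus\CL_2^\vee$. In the chain
\[
\Lie(\Lambda\cap\Lambda')\subset\Lie\Lambda\cap\Lie\Lambda'\subset\Lie\Lambda+\Lie\Lambda'\subset\Lie(\Lambda+\Lambda'),
\]
the middle step therefore has length at least $2s$. It follows that the outer steps are equalities, and that the remaining elementary divisors are units. This proves (i) and (ii).

The Kodaira--Spencer maps of $X$ and $X'$ correspond under $\varphi$. So the differential of the projection takes values in the lattice of those $\vartheta\in\Hom(\CL_2,\CL_1)$ for which $\varphi\vartheta\varphi^{-1}$ is integral. By (i), this lattice has colength $\delta(\nu)$, which gives (iii).
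\end{proof}

\section{Exponential sums on Heisenberg groups}

\subsection{Heisenberg groups}\label{ss:heis}
Let $V=V^\rmm\oplus V^\rmb\oplus V^\rme$ be a hermitian space over $E_p$, where $V^\rmm$ and $V^\rme$ are isotropic, dual to each other, and orthogonal to $V^\rmb$. Let $\fy=\Hom(V^\rme,V^\rmb)$, and let $\fz$ be the space of skew-hermitian maps $V^\rme\to V^\rmm$. The unipotent radical $N$ of the stabilizer of $V^\rmm$ consists of the elements
\begin{equation}\label{matrix}
g(y,c)=\begin{pmatrix}1&-y^*&c-\frac12y^*y\\&1&y\\&&1\end{pmatrix},\qquad y\in\fy,\ c\in\fz .
\end{equation}
With $[y,y']=y'^*y-y^*y'$, the group law is $g(y,c)g(y',c')=g(y+y',c+c'+\frac12[y,y'])$.

Let $\Herm_r$ be the space of hermitian forms on $\BF^r$, and give $\BF^e$ a nondegenerate hermitian form. We call $\bar y\in\Hom(\BF^r,\BF^e)$ \emph{isotropic} if $\bar y^*\bar y=0$. For $\bar c\in\Herm_r$ put
\[
\rk(\bar y,\bar c)=\rk\begin{pmatrix}\bar c&\bar y^*\\\bar y&0\end{pmatrix}=2\rk\bar y+\rk(\bar c|_{\ker\bar y}).
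\]
Let $\Lambda=\Lambda^\rmm\oplus\Lambda^\rmb\oplus\Lambda^\rme$ be a self-dual lattice with summands of ranks $r,e,r$. Then $pg(y,c)$ is integral if and only if $py$, $pc$ and $py^*y$ are integral. In that case let $\bar y$ be the reduction of $py$, which is isotropic. Let $\bar c\in\Herm_r$ be the reduction of $pc$, divided by a fixed unit of trace zero. The type of $(\Lambda,g(y,c)\Lambda)$ is the rank of $pg(y,c)$ modulo $p$. Since $py^*y$ vanishes modulo $p$ on $\ker\bar y$, we get
\begin{equation}\label{type}
\text{type of }(\Lambda,g(y,c)\Lambda)=\rk(\bar y,\bar c).
\end{equation}

\subsection{The divisibility estimate}
In this subsection we drop the bars. Put
\[
w_{m,u}(s)=\qbin{m-2s}{u-s}.
\]
We define functions $\eta^{r,e}_u\colon\Herm_r\to\BZ$, which depend only on the rank, by induction on $r$. For $e<0$ they are zero. For $e\ge0$ they are determined by
\[
\sum_{U\subset\BF^r}\eta^{r-h,e-2h}_{u-2h}(c|_U)=w_{2r+e,u}(\rk c).
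\]
Here and below, $U$ runs through subspaces and $h$ denotes the codimension of $U$. Note that $\eta^{r,e}_u=0$ for $u<0$. Let $0\le e\le e'$, and let $y\in\Hom(\BF^r,\BF^e)$ be isotropic. Then $2\rk y\le e'$, and the definition applied to $\ker y$ gives
\begin{equation}\label{expand}
w_{2r+e',u}(\rk(y,c))=\sum_{U\subset\ker y}\eta^{r-h,e'-2h}_{u-2h}(c|_U).
\end{equation}
Set
\[
Q_{r,e,u}(l)=ur+l(e-2u+2l),\qquad B(r,e,u)=\min_{0\le l\le\min(r,u/2)}Q_{r,e,u}(l),
\]
where $l$ is an integer, and $B=\infty$ for $u<0$. The function $B$ is increasing in $e$. We have
\[
2rh+h(e-2h)+Q_{r-h,e-2h,u-2h}(l)=Q_{r,e,u}(h+l)+h(u-2h-2l),
\]
and therefore
\begin{equation}\label{Bineq}
2rh+h(e-2h)+B(r-h,e-2h,u-2h)\ \ge\min_{h\le l\le\min(r,u/2)}Q_{r,e,u}(l).
\end{equation}
Fix a nontrivial character $\psi\colon\BF_p\to C^\times$.

\begin{proposition}\label{sums}
For every $\theta\in\Herm_r$,
\[
\val\Bigl(\sum_{c\in\Herm_r}\eta^{r,e}_u(c)\,\psi(\tr\theta c)\Bigr)\ge B(r,e,u).
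\]
\end{proposition}
\begin{proof}
We use induction on $r$, and may assume $e\ge0$. For $e'\ge e$ consider
\[
M^{r,e}_{e',u}(\theta)=\sum_{y\text{ isotropic}}\ \sum_{c}w_{2r+e',u}(\rk(y,c))\,\psi(\tr\theta c),\qquad y\in\Hom(\BF^r,\BF^e).
\]
The Gauss sum of a nondegenerate hermitian form of rank $s$ is $q^s$. Hence the number of isotropic maps $\BF^h\to\BF^e$ is
\[
p^{-h^2}\sum_{\theta'\in\Herm_h}q^{e(2h-\rk\theta')},
\]
which has valuation at least $h(e-h)$. The restriction map from $\Herm_r$ to the forms on $U$ has a kernel of order $p^{2rh-h^2}$. Now insert \eqref{expand} into $M^{r,e}_{e',u}(\theta)$. If the proposition holds in dimension $r-h$, the term belonging to $U$ has valuation at least
\[
h(e-h)+2rh-h^2+B(r-h,e'-2h,u-2h)\ge B(r,e,u),
\]
by \eqref{Bineq}. This has two consequences. First, the induction hypothesis gives
\begin{equation}\label{Mbound}
\val M^{r-1,e}_{e',u}(\theta')\ge B(r-1,e,u)\qquad\text{for all }e'\ge e,\ u,\ \theta' .
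\end{equation}
Second, for $e'=e$ the term with $h=0$ is the sum in the proposition. So it suffices to prove $\val M^{r,e}_{e,u}(\theta)\ge B(r,e,u)$. Put $m=2r+e$.

\emph{The case $\theta=0$.} By \eqref{theta} and \eqref{type}, $M^{r,e}_{e,u}(0)$ is the integral over $N$ of the function $\Theta_u$ for the unitary group in $m$ variables. It is thus the value at the identity of the constant term of $\Theta_u$ on the Levi subgroup $\GL_r(E_p)\times\U(e)$. By \eqref{satake}, this constant term has Satake transform
\[
p^{u(m-u)}\sum_{i+j+k=u}e_i(\xi)\,e_j(\xi^{-1})\,e_k(\xi'),
\]
where $\xi$ and $\xi'$ are the parameters of the two factors. Here $e_i(\xi)$ is $p^{-i(r-i)}$ times the transform of a minuscule double coset, and $e_k(\xi')=p^{-k(e-k)}\Sat(\Theta_k)$. Only the terms with $i=j$ contribute at the identity. For them $0\le i\le r$ and $0\le k=u-2i\le e$, and the contribution has valuation at least
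\[
u(m-u)-2i(r-i)-k(e-k)=Q_{r,e,u}(i)+k(r-i)+i(e-k)\ge B(r,e,u).
\]
This also settles the case $r=0$.

\emph{The case $\theta\ne0$.} After a change of basis, $\theta=\diag(\theta',1)$. Fix the restriction $(y',c')$ of $(y,c)$ to $\BF^{r-1}$. Let $J$ be the associated hermitian matrix of size $r-1+e$, and let $s$ be its rank. The remaining variables are a column $v$ and a diagonal entry $x\in\BF_p$. If $v$ is not in the image of $J$, then neither the rank nor the isotropy of $y$ depends on $x$, and the sum over $x$ vanishes. If $v=Jv'$, then $y$ is isotropic whenever $y'$ is. The rank is then $s$ for $x=v'^*Jv'$, and $s+1$ otherwise. Summing over $x$ and $v$ gives
\[
q^s\bigl(w_{m,u}(s)-w_{m,u}(s+1)\bigr)=q^uw_{m-1,u}(s)+q^{m-u}w_{m-2,u-2}(s).
\]
The equality follows from the two Pascal rules for Gaussian binomials, since $m-2s\ge2$. Hence
\[
M^{r,e}_{e,u}(\theta)=q^uM^{r-1,e}_{e+1,u}(\theta')+q^{m-u}M^{r-1,e}_{e,u-2}(\theta').
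\]
We conclude by \eqref{Mbound} and the identities
\[
u+Q_{r-1,e,u}(l)=Q_{r,e,u}(l),\qquad m-u+Q_{r-1,e,u-2}(l)=Q_{r,e,u}(l+1).\qedhere
\]
\end{proof}

\section{Proof of the integrality theorem}

\subsection{The minuscule operator}
For $0\le i\le a$ and $0\le j\le b$, let $\kappa^+(i,j)$ be the sum of the first $i$ entries of $\alpha$ and the first $j$ entries of $\beta$. Define $\kappa^-(i,j)$ in the same way with the last entries. Put $t=i+j$. The corresponding sums for $\rho$ are $\frac12t(n-t)-j(a-i)$ and $-\frac12t(n-t)+i(b-j)$. Hence
\begin{equation}\label{weights}
\begin{aligned}
\kappa^+(i,j)&\le(\chi_1+\dots+\chi_t)-\tfrac12t(n-t)+j(a-i),\\
-\kappa^-(i,j)&\le-(\chi_n+\dots+\chi_{n+1-t})-\tfrac12t(n-t)+i(b-j).
\end{aligned}
\end{equation}

Let $n=2m$, and let $z$ be a closed point of the special fiber of $\CZ_1$ whose triple is split. If $\nu_1$ has $i$ entries $1$, then $\delta(\nu)=(m-i)(a-i)$. By Lemma \ref{smooth}, $\CZ_1$ is smooth at $z$, and at all $O_C$-points reducing to $z$ the section $\sigma_\Pi$ has valuation at least
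\[
(m-i)(a-i)-\kappa^+(i,m-i)\ge m^2/2-(\chi_1+\dots+\chi_m).
\]
By Proposition \ref{generic}, this proves Theorem \ref{local} for $\Pi$.

\subsection{Reduction to a sum over a Heisenberg group}\label{ss:reduction}
Fix $t\le n/2$. Let $z$ be a closed point of the special fiber of $\CZ=\CZ_0$, with images $z_1,z_2$ in $S$. By Proposition \ref{generic}, we may assume that the biconnected part of its triple is split and pure. Let $\nu^\rmb$ be the invariant of this part and $R^\rmb$ its deformation ring.

Let $R_1=\hat\CO_{S,z_1}$, and let $R_1^\rmb$ be the deformation ring of the biconnected part at $z_1$. Every deformation of a $p$-divisible group is filtered by its multiplicative and connected parts. The middle graded piece gives a map $R_1^\rmb\to R_1$. This map has a retraction, given by products, so it is formally smooth. Hence
\[
R=R_1\hat\otimes_{R_1^\rmb}R^\rmb
\]
is formally smooth over $W$. By Lemma \ref{smooth}, the Jacobian of $R$ over $R_1$ is divisible by $p^{\delta(\nu^\rmb)}$.

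The ring $\hat\CO_{\CZ,z}$ is a finite $R$-algebra. Indeed, at a geometric point of the closed fiber, each of the three graded pieces of the triple is constant. Over a perfect field a triple is the product of these pieces, so the closed fiber is a single point. By duality for finite maps, the completion of $\omega_{\CZ/S}$ at $z$ is $\Hom_R(\hat\CO_{\CZ,z},R)$. Under this identification, the section $\tr$ is the trace to $R$ multiplied by the Jacobian. Moreover, $\hat\CO_{\CZ,z}$ is generated as an $R$-module by the image of $\CO_{S,z_2}$. Since $R$ is formally smooth, the integrality of a trace can be tested at the points of $R$ with values in finite extensions of $W$.

Fix such a point. It gives an abelian scheme $A$ over $O_C$, with $X=A[p^\infty]$, $\Lambda=T_pA$ and $V=V_pA$. Let $\Lambda^\rmm$ be the Tate module of the multiplicative part, and choose an isotropic complement $\Lambda^\rme$ of $(\Lambda^\rmm)^\perp$. It defines a section of the \'etale quotient of $X$ and, dually, a retraction onto the multiplicative part. So we get decompositions as in \S\ref{ss:heis},
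\[
X=X^\rmm\times X^\rmb\times X^\rme,\qquad\Lambda=\Lambda^\rmm\oplus\Lambda^\rmb\oplus\Lambda^\rme .
\]
The point of $R^\rmb$ gives a lattice $\Lambda'^\rmb$, and the ordinary part of $z$ gives lattices $\Lambda'^\rmm$ and $\Lambda'^\rme$. Let $\Lambda'$ be their sum. The points of $\hat\CO_{\CZ,z}$ above the given point of $R$ are the self-dual lattices $\Lambda''\subset p^{-1}\Lambda$ with the same graded pieces as $\Lambda'$. These are the lattices $g\Lambda'$ with $g$ in
\[
\Omega=\{g\in N\mid pg\Lambda'\subset\Lambda\}.
\]
Let $N_\Lambda$ and $N_{\Lambda'}$ be the stabilizers in $N$. For $F\in\CV\otimes\CO_{S,z_2}$ put
\[
\Phi(g)=\varphi^{-1}F(A_{g\Lambda'})\in\CV(A)[1/p],\qquad
\Sigma=\sum_{g\in\Omega/N_{\Lambda'}}\Theta_t(\Lambda,g\Lambda')\,\Phi(g).
\]
We measure valuations with respect to the lattice $\CV(A)$. Theorem \ref{local} is now reduced to the inequality
\begin{equation}\label{goal}
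\delta(\nu^\rmb)+\val\Sigma\ \ge\ t(n-t)-c_t .
\end{equation}

\subsection{Decomposition of the sum}\label{ss:decomp}
Choose a basis $x_j$ of $\Lambda^\rme$ such that the $p^{-\varepsilon_j}x_j$ form a basis of $\Lambda'^\rme$, with $\varepsilon_j\in\{-1,0,1\}$. By the Cartan decomposition we may write
\[
\Lambda^\rmb=\Lambda^\rmb_1\oplus\Lambda^\rmb_0\oplus\Lambda^\rmb_{-1},\qquad\Lambda'^\rmb=\bigoplus_ip^{-i}\Lambda^\rmb_i,
\]
where $\Lambda^\rmb_i$ is dual to $\Lambda^\rmb_{-i}$ and orthogonal to the other two summands. Let $\Lambda^\rme_0$ be the span of the $x_j$ with $\varepsilon_j=0$. We call the sum of $\Lambda^\rme_0$, its dual in $\Lambda^\rmm$, and $\Lambda_0^\rmb$ the \emph{middle part} of $\Lambda$. Let $r$ and $e$ be the ranks of $\Lambda^\rme_0$ and $\Lambda^\rmb_0$. Then $(\Lambda,\Lambda')$ has type $s$, where $n-2s=2r+e$. We put $u=t-s$, so that $u\le r+e/2$.

By Lemma \ref{smooth}, the elementary divisors of $A\to A_{\Lambda'}$ on $\CL_1$ and $\CL_2$ are given by
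\[
\nu_1=(-\varepsilon,\nu^\rmb_1),\qquad\nu_2=(\nu^\rmb_2,\varepsilon).
\]
By purity, one of these tuples has $r$ zero entries and the other has $r+e$. Let $i^\pm$ and $j^\pm$ be the numbers of entries $\pm1$ in $\nu_1$ and $\nu_2$. Then $i^\pm+j^\pm=s$, and
\begin{equation}\label{delta}
\delta(\nu)=j^+(a-i^+)+i^-(b-j^-)=\delta(\nu^\rmb)+\delta_\fy+\delta_\fz,
\end{equation}
where
\[
\delta_\fy=\sum_j\ \sum_{x\in(\nu_1^\rmb,-\nu_2^\rmb)}(\varepsilon_j-x)_+,\qquad\delta_\fz=\sum_{j,k}(\varepsilon_j+\varepsilon_k)_+ .
\]

Let $\fy_\Lambda,\fz_\Lambda$ and $\fy_{\Lambda'},\fz_{\Lambda'}$ be the lattices of maps which are integral for $\Lambda$ and $\Lambda'$. They parametrize $N_\Lambda$ and $N_{\Lambda'}$. Let $\fy_\md,\fz_\md$ be the analogous lattices for the middle part. By \eqref{matrix}, the element $g(y,c)$ lies in $\Omega$ if and only if
\[
y\in\fy_1:=p^{-1}\Hom(\Lambda'^\rme,\Lambda^\rmb)\cap p^{-1}\Hom(\Lambda^\rme,\Lambda'^\rmb),\qquad c-\tfrac12y^*y\in p^{-1}\Hom(\Lambda'^\rme,\Lambda^\rmm).
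\]
Put $\fz_1=\fz\cap p^{-1}\Hom(\Lambda'^\rme,\Lambda^\rmm)$. For $i,j\in\{-1,0,1\}$, not both zero, we have $\max(i,j)-1=\min(0,i+j)$. Comparing matrix entries, we find
\[
\fy_1=\fy_\Lambda+\fy_{\Lambda'}+p^{-1}\fy_\md,\qquad\fz_1=\fz_\Lambda+\fz_{\Lambda'}+p^{-1}\fz_\md,\qquad[\fz_1:\fz_{\Lambda'}]=p^{\delta_\fz+r^2}.
\]
If $y\in\fy_1$ kills the $x_j$ with $\varepsilon_j\ne0$, then $y^*y$ is supported in the middle block. Separating hermitian and skew-hermitian parts, we get for such $y$
\begin{equation}\label{omega}
g(y,c)\in\Omega\iff c\in\fz_1\text{ and }py^*y\text{ is integral}.
\end{equation}

It follows that each double coset in $N_\Lambda\backslash\Omega/N_{\Lambda'}$ has a representative $g(y,c)$ supported on the middle part. This representative has a reduction $(\bar y,\bar c)$ as in \S\ref{ss:heis}, and $(\Lambda,g\Lambda')$ has type $s+\rk(\bar y,\bar c)$ by \eqref{type}.

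Both $\bar y$ and $\bar c|_{\ker\bar y}$ depend only on the double coset. This is clear for $\bar y$, which is the middle component of $py$ modulo $p$. For the form, take any $g(y,c)\in\Omega$ and restrict to $\{x\in\Lambda_0^\rme\mid y(x)\in\Lambda^\rmb+\Lambda'^\rmb\}$. There we can write $y=y'+y''$, with $y'$ valued in $\Lambda^\rmb$ and $y''$ in $\Lambda'^\rmb$. By the group law, $c-\frac12[y',y'']$ modulo integral forms is independent of this choice and is constant on the double coset. For a representative in the middle part it equals $c$.

For a subspace $U\subset\Lambda^\rme_0/p=\BF^r$ of codimension $h$, we can therefore define a function on $N_\Lambda\backslash N/N_{\Lambda'}$ by
\[
\Theta_U(g)=\begin{cases}\eta^{r-h,e-2h}_{u-2h}(\bar c|_U)&\text{if $g\in\Omega$ and $U\subset\ker\bar y$,}\\0&\text{otherwise.}\end{cases}
\]
By \eqref{theta} and \eqref{expand},
\[
\Sigma=\sum_U\Sigma_U,\qquad\Sigma_U=\sum_{g\in N/N_{\Lambda'}}\Theta_U(g)\Phi(g).
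\]
We prove \eqref{goal} for each $\Sigma_U$. We may assume $2h\le\min(u,e)$, since otherwise $\Theta_U=0$.

Change the basis of $\Lambda^\rme_0$ so that $U$ is spanned by all of its vectors except $x_1,\dots,x_h$. Let $L\subset\fy$ be the lattice of those $y$ with
\[
y(x_j)\in p^{-1}(\Lambda^\rmb\cap\Lambda'^\rmb)\quad(j\le h),\qquad y(x_j)\in\Lambda^\rmb\quad(j>h).
\]
The support of $\Theta_U$ lies above $L+\fy_{\Lambda'}$. For $y\in L$ write $y=y_1+y_2$, where $y_1$ kills the $x_j$ with $j\le h$ and $y_2$ kills the others. Put
\[
\tilde g(y,c)=g(y_1,0)\,g(y_2,c).
\]
Let $G(y)$ be the part of $\Sigma_U$ which lies above the class of $y$ in $\fy/\fy_{\Lambda'}$. Since $g(y_1,0)\in N_\Lambda$, the equivalence \eqref{omega} gives
\begin{equation}\label{G}
\begin{gathered}
\Sigma_U=\sum_{y\in L/(L\cap\fy_{\Lambda'})}G(y),\\
G(y)=\mathbf 1(py_2^*y_2\text{ integral})\sum_{c\in\fz_1/\fz_{\Lambda'}}\eta^{r-h,e-2h}_{u-2h}(\bar c|_U)\,\Phi(\tilde g(y,c)).
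\end{gathered}
\end{equation}
Here $\bar c$ is the reduction of the middle block of $c$.

\subsection{Regular functions}
Let $Y$ be a $p$-divisible group over $O_C$. We call a function on $T_pY$ \emph{regular} if it comes from an element of $\CO(Y[p^k])$, for some $k$, through the map $T_pY\to Y[p^k](O_C)$. The space $\fy$ is the rational Tate module of a power of $X^\rmb$, and $\fz$ is that of a multiplicative $p$-divisible group. So this notion applies to $L$ and to $L\times\fz_1$.

\begin{lemma}\label{trace}
Let $G$ be a regular function on $L$ which is invariant under a sublattice $L_0$. Then $\val\bigl(\sum_{y\in L/L_0}G(y)\bigr)\ge\deg(L/L_0)$.
\end{lemma}
\begin{proof}
Write $L=T_pY$, and let $Y'$ be the kernel of $Y_{L_0}\to Y$. For large $k$, the group $Y'$ is the quotient of $Y[p^k]$ by the closure of $L_0/p^kL$. By flatness, invariance under this closure can be checked on the generic fiber. So $G$ descends to $Y'$, and the sum is its trace. The different of $Y'$ is generated by an element of $O_C$ of valuation $\deg Y'$; see \cite[Appendice]{Ray} and \cite{Far}.
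\end{proof}

\begin{lemma}\label{regular}
Put $\kappa_h=\kappa^+(i^++h,j^++h)-\kappa^-(i^-+h,j^-+h)$. Then $p^{\kappa_h}\Phi(\tilde g(y,c))$ is a regular function on $L\times\fz_1$ with values in $\CV(A)$.
\end{lemma}
\begin{proof}
Choose $j$ so large that $L$ and $\fz_1$ are integral for the self-dual lattice $\Lambda^+=p^{-j}\Lambda^\rmm\oplus\Lambda^\rmb\oplus p^j\Lambda^\rme$. Then choose $k$ large. Let $\CA$ be the $p^{2k}$-torsion of the $p$-divisible group with Tate module $L\times\fz_1$. It is finite, flat and connected over $O_C$. The entries of \eqref{matrix} define homomorphisms over $\CA$ between the three factors of $X_{p^k\Lambda^+}[p^{2k}]$, with $y^*$ the Cartier dual of $y$. So $g(y_1,0)$ and $\tilde g$ define automorphisms of this group scheme over $\CA$. Apply $\tilde g$ to the closure of $\Lambda'/p^k\Lambda^+$, and divide $A_{p^k\Lambda^+}$ by the image. This gives an abelian scheme over $\CA$ which interpolates the $A_{\tilde g\Lambda'}$. It inherits the PEL structure, as one checks on the generic fiber. The resulting map $\CA\to S$ factors through $\Spec\CO_{S,z_2}$, so $F$ is a regular section over $\CA$.

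It remains to bound the denominator of $\varphi^{-1}$. This involves only the connected parts, so we work in $V^\rmm\oplus V^\rmb$, and write $\Lambda^\circ,\Lambda'^\circ$ for the intersections of $\Lambda,\Lambda'$ with this space. Let $\Lambda_h^\rmm\subset\Lambda^\rmm$ be spanned by the vectors dual to $x_1,\dots,x_h$. The lattice
\[
\Lambda^\sharp=\Lambda^\circ+\Lambda'^\circ+p^{-1}\Lambda_h^\rmm
\]
is stable under $g(y_2,c)$, and $\Lambda^\circ$ is stable under $g(y_1,0)$. Hence
\[
\Lambda^\circ=g(y_1,0)\Lambda^\circ\ \subset\ g(y_1,0)\Lambda^\sharp=\tilde g\Lambda^\sharp\ \supset\ \tilde g\Lambda'^\circ .
\]
By the construction above, these inclusions come from isogenies over $\CA$. Their kernels are isomorphic to the constant group schemes attached to $\Lambda^\sharp/\Lambda^\circ$ and $\Lambda^\sharp/\Lambda'^\circ$. The cokernel of an isogeny on Lie algebras depends only on its kernel. By Lemma \ref{smooth}(ii), the $(\tau,\bar\tau)$-parts of the two cokernels are therefore free over $\CO(\CA)/p$, of ranks $(i^++h,j^-+h)$ and $(i^-+h,j^++h)$.

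Over the local ring $\CO(\CA)$, a square matrix whose cokernel is free of rank $l$ over $\CO(\CA)/p$ is equivalent to $\diag(p,\dots,p,1,\dots,1)$, with $l$ entries $p$. So on $\CL_1$ the map $\varphi$ is a product of invertible matrices, one diagonal matrix with $i^++h$ entries $p$, and one with $i^-+h$ entries $p^{-1}$. By duality the same holds on $\CL_2$, with $j^++h$ and $j^-+h$. The weights of $V_\kappa$ lie in the convex hull of the Weyl orbit of $\kappa$. Hence $p^{\kappa_h}\varphi^{-1}$ is integral on $\CV$.
\end{proof}

\subsection{The estimate}\label{ss:estimate}
We bound the three operations in \eqref{G} in turn.

First, the coordinate ring of a finite multiplicative group scheme has its characters as a basis. By Lemma \ref{regular} we can therefore write
\[
p^{\kappa_h}\Phi(\tilde g(y,c))=\sum_\theta\Phi_\theta(y)\,\theta(c),
\]
where $\theta$ runs through the characters of $\fz_1/\fz_{\Lambda'}$ and each $\Phi_\theta$ is regular on $L$. The map $c\mapsto\bar c|_U$ on $\fz_1/\fz_{\Lambda'}$ is surjective, with kernel of order $p^{\delta_\fz+2rh-h^2}$. By Proposition \ref{sums}, the sum over $c$ multiplies each $\Phi_\theta$ by a constant of valuation at least
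\[
\delta_\fz+2rh-h^2+B(r-h,e-2h,u-2h).
\]

Second, $py_2$ takes values in $\Lambda^\rmb$, and
\[
p^{h^2}\,\mathbf 1(py_2^*y_2\text{ integral})=\sum_{\theta'\in\Herm_h}\psi\bigl(\tr\theta'(py_2)^*(py_2)\bigr).
\]
Each summand is a product of Weil pairings on $X^\rmb[p]$, so it is regular on $L$.

Third, $\deg(L/(L\cap\fy_{\Lambda'}))$ is at least the length of $\Lie L/(\Lie L\cap\Lie\fy_{\Lambda'})$. We compute this length for each $x_j$ by Lemma \ref{smooth}. The contribution of $x_j$ is $\sum_x(\varepsilon_j-x)_+$, where $x$ runs through $(\nu_1^\rmb,-\nu_2^\rmb)$. For $j\le h$ there is in addition a contribution $1$ from each of the $e$ zero entries. The total is $\delta_\fy+he$.

We now apply Lemma \ref{trace} to a multiple of $G$. With \eqref{delta} and \eqref{Bineq}, we obtain
\begin{equation}\label{almost}
\begin{aligned}
\delta(\nu^\rmb)+\val\Sigma_U&\ge\delta(\nu)+2rh+h(e-2h)+B(r-h,e-2h,u-2h)-\kappa_h\\
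&\ge\delta(\nu)+Q(l)-\kappa_h .
\end{aligned}
\end{equation}
Here $Q=Q_{r,e,u}$, and $l$ is the least integer at which $Q$ takes its minimum on $h\le l\le\min(r,u/2)$. If $l>h$, then $Q(l)-Q(l-1)=e-2u+4l-2$ is negative. Since $2u\le2r+e$, this gives $2l\le r$. Hence
\begin{equation}\label{range}
l=h\ \text{ or }\ h\le l\le r-h;\qquad\text{and}\qquad h\le u-l\le r+e-h .
\end{equation}

Put $(l_1,l_2)=(l,u-l)$ if $\nu_1$ has $r$ zero entries, and $(l_1,l_2)=(u-l,l)$ otherwise. For a decreasing sequence of length $m'$, consider the sum of its first $k$ terms minus the sum of its last $k$ terms. This is a concave function of $k$, symmetric under $k\mapsto m'-k$. We apply this to $\alpha$ with its first $i^+$ and last $i^-$ entries removed, and likewise to $\beta$. By \eqref{range} we get
\[
\kappa_h\le\kappa^+(i^++l_1,j^++l_2)-\kappa^-(i^-+l_1,j^-+l_2).
\]
Both pairs of arguments have sum $s+u=t$. So \eqref{weights} and \eqref{delta} give
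\begin{align*}
\kappa_h&\le c_t-t(n-t)+(j^++l_2)(a-i^+-l_1)+(i^-+l_1)(b-j^--l_2)\\
&=c_t-t(n-t)+\delta(\nu)+(u-l)r+l(r+e)-2l(u-l)\\
&=c_t-t(n-t)+\delta(\nu)+Q(l).
\end{align*}
Together with \eqref{almost}, this proves \eqref{goal}, and hence Theorem \ref{local}. \qed

\section{The action on cohomology}

In this section we work over $O_p$ again. We extend the integral correspondences to $\bar S$ and verify the relations between them.

\subsection{Admissible supports}
Let $\pi\colon\bar S\to S^*$ be the map to the minimal compactification. We recall the following from \cite[Thm.~6.4.1.1, Thm.~7.2.4.1]{Lan1}. The boundary of $S^*$ is stratified by moduli spaces $S'$ of the same kind as $S$, of smaller signature. A point of $S'$ records the abelian part of the degenerating abelian variety. The inverse image of $S'$ is a union of strata of $D$, each smooth over $S'$. So, if $S'$ has relative dimension $d'$, the fibers of $\pi$ over $S'$ have dimension at most $d-d'-1$. Moreover, for every subcanonical extension $\CE$ of an automorphic bundle,
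\begin{equation}\label{lan}
R^i\pi_*\CE=0\qquad(i>0),
\end{equation}
by \cite[Thm.~3.9 and \S7]{Lan2}.

We call a closed subset $\Gamma\subset S^*\times S^*$ \emph{admissible} if, at each geometric point of $\Gamma$, the two abelian parts are isogenous, compatibly with the $O_E$-actions and with the polarizations up to a scalar. This condition is stable under finite unions, transposition and composition. For $(x,y)\in\Gamma$, we have $x\in S$ if and only if $y\in S$. The closure of a Hecke correspondence is admissible, because isogenous abelian varieties have isogenous semi-abelian reductions.

In characteristic $p$, an isogeny class is a countable union of images of a Rapoport--Zink space. Apply \eqref{hamacher} to the stratum $S'$ containing a point $x$, where we now allow $S'=S$. This gives
\begin{equation}\label{fiber}
\dim\bigl(\Gamma\cap p_1^{-1}(x)\bigr)\le\begin{cases}\dim\CO_{S',x}-1&\text{if $x$ has characteristic $p$,}\\0&\text{if $x$ has characteristic $0$.}\end{cases}
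\end{equation}

Let $\CE$ be $\CV$ or $\CV(-D)$. On $\bar S\times\bar S$ put $\CK=p_1^*\CE\otimes p_2^*(\CE^\vee\otimes\Omega^d_{\bar S})$. Let $H^j_\Gamma$ be the cohomology of $\CK$ with supports in the inverse image of $\Gamma$.

\begin{lemma}\label{depth}
Let $\Gamma$ be admissible.
\begin{enumerate}
\item[(i)] If $\Gamma$ does not meet $(S\times S)[1/p]$, then $H^d_\Gamma=0$.
\item[(ii)] If $\Gamma$ meets neither $S\times S$ nor the generic fiber, then $H^{d+1}_\Gamma=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By the logarithmic Kodaira--Spencer isomorphism, $\CV^\vee\otimes\Omega^d_{\bar S}$ is a subcanonical extension. After exchanging the two factors if necessary, we may assume that $\CE$ is subcanonical. By \eqref{lan}, $\CF=R\pi_*\CE$ is then a sheaf. By Grothendieck duality and the K\"unneth formula, the direct image of $\CK[d]$ on $S^*\times S^*$ is $R\mathcal{H}om(p_2^*\CF,p_1^!\CF)$. Hence
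\[
H^{d+j}_\Gamma=\varinjlim_k\Ext^j(\mathcal G_k,\CF),\qquad\mathcal G_k=Rp_{1*}(\CO_{\Gamma_k}\otimes^Lp_2^*\CF),
\]
where the $\Gamma_k$ are the infinitesimal neighborhoods of $\Gamma$. This group vanishes if, for every $i$, the depth of $\CF$ exceeds $i+j$ at each point $x$ in the support of $H^i(\mathcal G_k)$. At such a point, the fiber $\Gamma\cap p_1^{-1}(x)$ is nonempty and has dimension at least $i$.

For $x\in S$, the depth is $\dim\CO_{S,x}$. Let $x$ lie in a boundary stratum $S'$, and put $k_x=\dim\CO_{S',x}$. By local duality, $H^l_x(\CF)$ is dual to the completed stalk of $R^{d-d'+k_x-l}\pi_*(\CE^\vee\otimes\Omega^d_{\bar S})$. This is zero for $l\le k_x$, by the bound on the fibers of $\pi$. So the depth is at least $k_x+1$. By \eqref{fiber}, the depth is at least $i+1$ in case (i), and at least $i+2$ in case (ii).
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Let $\mathcal R$ be the direct limit of the groups $H^d_\Gamma$ over all admissible $\Gamma$. Cup product and the trace along $p_{13}$ define the composition
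\[
k\circ k'=p_{13*}(p_{12}^*k\cup p_{23}^*k'),
\]
which makes $\mathcal R$ a ring, as in \cite{CR}. By the K\"unneth formula and Serre duality, forgetting supports gives a ring homomorphism
\[
\mathcal R\to H^d(\bar S\times\bar S,\CK)=\End_{D(O_p)}\bigl(R\Gamma(\bar S,\CE)\bigr).
\]
Restriction to $(S\times S)[1/p]$ respects composition. It is injective on $\mathcal R$, by Lemma \ref{depth}(i) and the localization sequence.

Let $T$ be one of the generators in Lemma \ref{generators}, and let $\Gamma$ be the closure of its support. By Theorem \ref{local}, or trivially for the central generators, $T$ defines a map $p_2^*\CV\to p_1^!\CV$. This gives a class of degree $d$ on $S\times S$ with support in $\Gamma$. In characteristic zero, the usual construction of $T$ on a toroidal compactification of the Hecke correspondence gives a class on $(\bar S\times\bar S)[1/p]$ with support above $\Gamma$. The two classes agree on $(S\times S)[1/p]$, so they glue by the Mayer--Vietoris sequence. By Lemma \ref{depth}(ii), the resulting class extends to an element $k_T\in H^d_\Gamma$.

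On $(S\times S)[1/p]$, these classes come from finite \'etale correspondences, and they compose according to the multiplication in the Hecke algebra. Since restriction is injective, the $k_T$ satisfy every relation which the generators $T$ satisfy. Thus $T\mapsto k_T$ extends to a ring homomorphism $\Hint\to\mathcal R$, and this is the only homomorphism which lifts the Hecke correspondences on $S[1/p]$. By construction, it induces the usual action after inverting $p$. \qed

\begin{remark}
The arguments of this section do not use that $p$ is inert. At a split prime they apply to the cohomological correspondences constructed in \cite{FP}, and show that the resulting operators commute.
\end{remark}

\begin{thebibliography}{99}

\bibitem{An} Anatolii Andrianov. \emph{Quadratic forms and Hecke operators.} Grundlehren der mathematischen Wissenschaften 286, Springer, 1987.

\bibitem{BP} George Boxer and Vincent Pilloni. \emph{Higher Coleman theory.} arXiv:2110.10251.

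\bibitem{CR} Andre Chatzistamatiou and Kay R\"ulling. \emph{Higher direct images of the structure sheaf in positive characteristic.} Algebra Number Theory 5 (2011), 693--775.

\bibitem{ERX} Matthew Emerton, Davide Reduzzi, and Liang Xiao. \emph{Unramifiedness of Galois representations arising from Hilbert modular surfaces.} Forum Math. Sigma 5 (2017), e29.

\bibitem{FP} Najmuddin Fakhruddin and Vincent Pilloni. \emph{Hecke operators and the coherent cohomology of Shimura varieties.} J. Inst. Math. Jussieu 22 (2023), 1--69.

\bibitem{Far} Laurent Fargues. \emph{La filtration de Harder--Narasimhan des sch\'emas en groupes finis et plats.} J. Reine Angew. Math. 645 (2010), 1--39.

\bibitem{Ham} Paul Hamacher. \emph{The geometry of Newton strata in the reduction modulo $p$ of Shimura varieties of PEL type.} Duke Math. J. 164 (2015), 2809--2895.

\bibitem{Laf} Vincent Lafforgue. \emph{Estim\'ees pour les valuations $p$-adiques des valeurs propres des op\'erateurs de Hecke.} Bull. Soc. Math. France 139 (2011), 455--477.

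\bibitem{Lan1} Kai-Wen Lan. \emph{Arithmetic compactifications of PEL-type Shimura varieties.} London Math. Soc. Monographs 36, Princeton University Press, 2013.

\bibitem{Lan2} Kai-Wen Lan. \emph{Higher Koecher's principle.} Math. Res. Lett. 23 (2016), 163--199.

\bibitem{Lau} Eike Lau. \emph{Frames and finite group schemes over complete regular local rings.} Doc. Math. 15 (2010), 545--569.

\bibitem{LRZ} Chao Li, Michael Rapoport, and Wei Zhang. \emph{Arithmetic fundamental lemma for the spherical Hecke algebra.} Manuscripta Math. 175 (2024), 1--51.

\bibitem{LTXZZ} Yifeng Liu, Yichao Tian, Liang Xiao, Wei Zhang, and Xinwen Zhu. \emph{On the Beilinson--Bloch--Kato conjecture for Rankin--Selberg motives.} Invent. Math. 228 (2022), 107--375.

\bibitem{Mo} Ben Moonen. \emph{Serre--Tate theory for moduli spaces of PEL type.} Ann. Sci. \'Ec. Norm. Sup\'er. 37 (2004), 223--269.

\bibitem{Pil} Vincent Pilloni. \emph{Higher coherent cohomology and $p$-adic modular forms of singular weights.} Duke Math. J. 169 (2020), 1647--1807.

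\bibitem{Rap} Michael Rapoport. \emph{Integral Hecke correspondences.} Lecture notes, Bonn, 2025.

\bibitem{Ray} Michel Raynaud. \emph{Sch\'emas en groupes de type $(p,\dots,p)$.} Bull. Soc. Math. France 102 (1974), 241--280.

\end{thebibliography}
\end{document}
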